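\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Recurrence via Finite Volume:\\No Weak Survival for the Contact Process on Amenable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a regular tree, the contact process has a phase in which it survives forever and yet abandons every finite region. On $\Z^d$ it has none, and amenability is the expected explanation. We prove that the thresholds for global and local survival coincide on every amenable quasi-transitive graph. We prove the same for every amenable unimodular random network. This covers all translation-invariant random environments on $\Z^d$ with symmetric infection rates, with no assumption of independence, ergodicity or finite moments.

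Our method is a two-step sprinkling argument in a finite graph, which we cut into patches and order by their median lifetimes. The first step shows that an infection started in a typical patch can reach a patch that lives at least as long. The second shows that seeds which rarely infect each other die almost independently. A patch with many such seeds would then outlive its own median. No expansion is needed.

The argument says nothing about the critical point itself, and it does not prove the expected converse for nonamenable graphs.
\end{abstract}

\section{Introduction}

An infection that never dies out need not stay anywhere. It may keep finding fresh vertices while each fixed vertex is eventually left alone. Whether a contact network allows this decides whether survival means that a disease is endemic, or only that it is passing through.

We study this question for the contact process, or SIS epidemic \cite{harris}. A \emph{network} is a locally finite graph with edge weights $w_{xy}=w_{yx}>0$ and recovery rates $\mu_x>0$. We regard a graph as a network in which all these numbers equal $1$. Given an infection rate $\lambda>0$, an infected vertex $x$ recovers at rate $\mu_x$ and infects each neighbor $y$ at rate $\lambda w_{xy}$. Let $\xi^A_t$ be the infected set at time $t$ when the process starts from $A$. The process \emph{survives} if $\xi^x_t\ne\emptyset$ for all $t$, and it \emph{survives locally} if $x\in\xi^x_t$ for arbitrarily large $t$. On a connected network $G$, the thresholds
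\[
\lambda_1(G)=\inf\{\lambda:\Pp_\lambda(\text{survival})>0\},\qquad
\lambda_2(G)=\inf\{\lambda:\Pp_\lambda(\text{local survival})>0\}
\]
do not depend on $x$. The interval between them is the phase of \emph{weak survival}.

This phase is empty on $\Z^d$, by the theorem of Bezuidenhout and Grimmett \cite{BG}. It is non-empty on the $d$-regular tree $\T_d$ for every $d\ge3$ \cite{pemantle,liggett96,stacey96}. The natural geometric difference is that $\Z^d$ is \emph{amenable}: it has finite sets $F$ for which $|\partial F|/|F|$ is arbitrarily small. For branching random walk on a quasi-transitive graph (one with finitely many orbits of vertices), amenability is indeed equivalent to the absence of weak survival \cite{stacey03}. For percolation, it rules out the analogous phase with infinitely many infinite clusters \cite{BK,BS}.

None of these arguments carries over to the contact process on a general amenable graph. The block construction of \cite{BG} steers the infection by the reflections of $\Z^d$. The spectral argument for branching random walk needs particles that do not interact. The Burton--Keane argument needs clusters that partition space, which directed clusters do not. This leaves the following question (see \cite{lyons,PS,swart} for background):
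\begin{center}
\emph{Does amenability rule out weak survival?}
\end{center}

We show that {\bf it does, on every quasi-transitive graph}, and that {\bf the conclusion persists under arbitrary stationary disorder}. To formulate the second statement, recall that a random connected rooted network $(G,o)$ is \emph{unimodular} \cite{AL} if it obeys the mass transport principle
\[
\E\sum_x f(G,o,x)=\E\sum_x f(G,x,o)
\]
for all measurable, isomorphism-invariant $f\ge0$. We write $B_R(x)$ for the ball of radius $R$ around $x$ in the graph distance, and we use the hyperfinite form of amenability from \cite[Section~8]{AL}.

\begin{definition}[Amenable networks]\label{def:amenable}
A unimodular random network $(G,o)$ is \emph{amenable} if for all $R<\infty$ and $\eps>0$ there is a random partition $\Pi$ of its vertices into finite sets such that $(G,\Pi,o)$ is unimodular and
\[
\Pp\big(B_R(o)\subseteq\Pi(o)\big)\ge1-\eps,
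\]
where $\Pi(o)$ is the part containing $o$.
\end{definition}

For example, take any random network with vertex set $\Z^d$ and a translation-invariant law. The component of the origin is amenable, as one sees by using a randomly shifted grid of large boxes. This includes lattices with random rates, and clusters of dependent or long-range percolation. The same construction applies to translation-invariant networks built on stationary point processes in $\mathbb R^d$, under the Palm measure.

\subsection{Main results}

\begin{theorem}[Amenable graphs]\label{thm:transitive}
Let $G$ be an infinite, connected, locally finite, amenable quasi-transitive graph. Then $\lambda_1(G)=\lambda_2(G)$. Moreover, for every $\lambda>\lambda_1(G)$ and every finite initial set, almost surely the process either dies out or infects every vertex at arbitrarily large times.
\end{theorem}

There is no condition on the growth of $G$. The theorem applies, for instance, to every Cayley graph of the Heisenberg, Grigorchuk and lamplighter groups.

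\begin{theorem}[Amenable random networks]\label{thm:random}
If $(G,o)$ is an amenable unimodular random network, then $\lambda_1(G)=\lambda_2(G)$ almost surely.
\end{theorem}

Here the degrees, the weights and the recovery rates may have arbitrary tails and arbitrary dependence.

Both theorems rest on a property of finite networks. To state its simplest form, define
\begin{equation}\label{eq:notation}
\theta^\lambda_T(x)=\Pp_\lambda(\xi^x_T\ne\emptyset),\qquad
r^\lambda_s(x)=\Pp_\lambda(x\in\xi^x_t\text{ for some }t\ge s).
\end{equation}

\begin{theorem}[Survival forces return in finite graphs]\label{thm:finite}
Fix $0<\lambda<\lambda''$ and $\alpha\in(0,1]$. There is a constant $c>0$ with the following property. For all $s$ and $\Delta$ there exists $T$ such that, in every graph with $n<\infty$ vertices and maximum degree at most $\Delta$,
\[
\frac1n\sum_x\theta^\lambda_T(x)\ge\alpha
\qquad\Longrightarrow\qquad
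\frac1n\sum_x r^{\lambda''}_s(x)\ge c .
\]
\end{theorem}

The point is that $c$ does not depend on $s$. In particular, suppose finite graphs of bounded degree converge locally to a limit on which the process survives at rate $\lambda$. Then at any larger rate, the infection on the finite graphs returns to its starting point after arbitrarily long times, with probability bounded below. This holds even if the limit is in its weak survival phase.

\begin{remark}
(i) The symmetry of the weights is needed. A process on $\Z$ that infects only to the right survives for large $\lambda$, but never locally.
(ii) Some homogeneity is needed too. Attaching a ray to one vertex of $\T_8$ gives an amenable graph that contains $\T_8$ and is contained in $\T_9$. The bounds $\lambda_1(\T_d)\le 1/(d-2)$ and $\lambda_2(\T_d)\ge1/(2\sqrt{d-1})$ from \cite{pemantle} show that it has a weak survival phase.
\end{remark}

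\medskip\noindent{\bf Proof ideas.}
Our strategy resembles the one that Borgs and Zhao \cite{BZ} used for the $2$-core of a percolated graph, and we follow them in using sprinkling and in cutting trees into segments. They turn a local certificate into a global property by two rounds of sprinkling, the second applied to large connected segments, and they use weak expansion as the global tie. Our local certificate is survival for a long time. Amenable graphs do not expand, so we need a different tie, and we use the fact that on a finite graph the infection must end. This lets us order disjoint patches of the graph by their median lifetimes. The order plays the role of the peeling order of a core.

The first sprinkling shows that the infection from a seed in a typical patch has a fixed positive chance of filling a patch that comes no earlier in the order. The seed therefore has a fixed positive chance of outliving the median lifetime of its own patch. The second sprinkling shows that seeds which rarely infect each other have almost uncorrelated lifetimes. Without local survival, a large patch contains many such seeds, and so it outlives its median with probability more than $1/2$. This is a contradiction. Both steps use one inequality (Lemma~\ref{lem:collision}), which converts collisions between independent infections into returns of a single infection.

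\medskip\noindent{\bf Open directions.}
We do not prove that every nonamenable quasi-transitive graph has a weak survival phase, which is the other half of the expected dichotomy. Our argument also leaves open whether the critical process dies out on an amenable quasi-transitive graph, and whether the complete convergence theorem holds there.

\subsection{Related works}

The closest earlier result is that of Bezuidenhout and Grimmett \cite{BG}, who also proved critical extinction and complete convergence on $\Z^d$; see \cite{liggett99} for an account. Chen and Yao extended their method to percolation clusters and i.i.d.\ environments in half-spaces \cite{CY,YC}. These proofs use independence and lattice symmetries, and Theorem~\ref{thm:random} needs neither. Disorder can change the nature of survival substantially: in one dimension it can produce a phase in which the process survives without growing linearly \cite{BDS}. Swart \cite{swart} studied the process on general groups and proved that survival with subexponential growth of the infection forces amenability. To our knowledge, the equality $\lambda_1=\lambda_2$ was open both for general amenable Cayley graphs and for general stationary environments on $\Z^d$.

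On the nonamenable side, weak survival is known for regular trees and for sufficiently nonamenable graphs \cite{schonmann}. See \cite{fernley} for recent work on $\lambda_2$ for trees, and \cite{PS} for the behavior of inhomogeneous trees. The percolation analogue of the converse, conjectured in \cite{BS}, was recently announced in \cite{OAI}.

For finite graphs, the relation between long survival and survival on the local limit has been studied for random regular graphs \cite{MV,LS}, for the configuration model \cite{NNS}, and for general locally convergent sequences \cite{JLM}. Those works concern the extinction time and the infection density. Theorem~\ref{thm:finite} concerns returns instead, and it assumes neither randomness nor a local limit.

Several of our ingredients have classical relatives. The computation in Lemma~\ref{lem:collision} is a Russo-type formula combined with the self-duality of the contact process. The count of disjoint progenies in Lemma~\ref{lem:order} is in the spirit of \cite{BK}. The link between vertex orderings and cores goes back to \cite{LW}.

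\section{Preliminaries}

\noindent{\bf Graphical representation.}
We place recovery marks on $\{x\}\times\mathbb R$ at rate $\mu_x$ and arrows from $x$ to $y$ at rate $\lambda w_{xy}$, as independent Poisson processes. An infection path moves forward in time, uses finitely many arrows, and avoids recovery marks. The \emph{descendants} of $(x,u)$ at time $t$ are the vertices $y$ such that an infection path leads from $(x,u)$ to $(y,t)$. The set $\xi^A_t$ consists of the descendants at time $t$ of $A\times\{0\}$.

The process is monotone in $A$, in $\lambda$ and in the network. On a finite network it dies out almost surely. On an infinite one, $\theta^\lambda_T(x)$ is the increasing limit of its values in finite subnetworks, because each path is finite. Besides \eqref{eq:notation}, we use
\[
p^\lambda(x,y)=\Pp_\lambda(y\in\xi^x_t\text{ for some }t\ge0).
\]
Finite networks need not be connected.

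\medskip\noindent{\bf Sources and collisions.}
Let $H$ be a finite network, let $h_x\ge0$ for each vertex $x$, and write $h(B)=\sum_{x\in B}h_x$. Add independent Poisson \emph{source points} on $\{x\}\times\mathbb R$ at rate $h_x$, and let $\zeta_t$ be the set of their descendants at time $t$. Then $\zeta$ is a stationary Markov chain, namely the contact process with spontaneous infections at rates $h_x$. We call it the \emph{source process}.

Two set-valued processes \emph{collide} if they intersect at some time $t\ge0$. Before they collide, they cannot tell whether they share their randomness.

\begin{lemma}[Independence until collision]\label{lem:coupling}
In a finite network, consider either the pair $(\xi^x,\xi^y)$ or the pair $(\xi^x,\zeta)$, built from one graphical representation. Up to and including the first collision, the pair has the same law as two independent processes with the same marginals.
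\end{lemma}

\noindent{\bf Repeated attempts.}
Fix a duration $s>0$ and a family of disjoint finite vertex sets. An \emph{attempt} in one of these sets, started at time $\sigma$, succeeds or fails according to the marks and arrows inside that set during $(\sigma,\sigma+s]$.

\begin{lemma}\label{lem:attempts}
Suppose that an attempt started at a deterministic time succeeds with probability at least $\kappa$, in each of the sets. Let attempts be started at stopping times $\sigma_1\le\sigma_2\le\dots\le\infty$, each in a set determined by the past, so that no two attempts in the same set overlap in time. Then
\[
\Pp(\sigma_K<\infty\text{ and the first $K$ attempts fail})\le(1-\kappa)^K .
\]
\end{lemma}

Both lemmas are standard. Their short proofs are in Appendix~\ref{app}.

\section{Long survival in finite networks}\label{sec:finite}

This section proves our main proposition. It says that a finite network cannot be densely covered by patches in which the infection splits into long-lived, non-interacting parts.

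\begin{definition}[Splitting patches]
Fix rates $\lambda<\lambda''$ and parameters $k,\alpha,T,\delta,\kappa$. A vertex set $A$ in a finite network $H$ is a \emph{splitting patch} if it contains distinct vertices $z_1,\dots,z_k$, called its \emph{seeds}, such that:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt,topsep=3pt]
\item $\theta^\lambda_T(z_i)\ge\alpha$ in $H$, for all $i$;
\item $\min\{p^{\lambda''}(z_i,z_{i'}),\,p^{\lambda''}(z_{i'},z_i)\}\le\delta$ in $H$, for all $i\ne i'$;
\item for all $i$, the rate-$\lambda$ process on the subnetwork induced by $A$, started from $z_i$, equals $A$ at time $1$ with probability at least $\kappa$.
\end{enumerate}
\end{definition}

\begin{proposition}[Splitting patches are rare]\label{prop:main}
For all $0<\lambda<\lambda''$ and $\alpha\in(0,1]$ there exist $k\in\mathbb N$ and $\delta\in(0,1)$ with the following property. For all $\rho,\kappa\in(0,1)$ there exists $T_0$ such that, for $T\ge T_0$, no network on $n<\infty$ vertices contains $\rho n$ or more disjoint splitting patches.
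\end{proposition}

It is essential that $k$ and $\delta$ are chosen before $\rho$ and $\kappa$, since in our applications the patches must be large enough to hold the seeds. Throughout the section the network is finite, and for $\lambda<\lambda'$ we write
\[
\Gamma(\lambda,\lambda')=4\,\frac{\lambda'+\lambda}{\lambda'-\lambda}.
\]

\subsection{From collisions to returns}

The next lemma is our sprinkling step. If an infection is likely to meet the descendants of some sources, and its rate is strictly larger than theirs, then it has a good chance of spending time on the sources themselves.

\begin{lemma}[Collisions force returns]\label{lem:collision}
Let $\zeta$ be the source process with infection rate $\lambda$ and source rates $h$. Let $\eta$ be an independent contact process without sources, with rate $\lambda'>\lambda$ and a deterministic initial set. Put $L_t=\int_0^t h(\eta_u)\,du$. Then
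\[
\Pp(\eta\text{ and }\zeta\text{ collide})\le\Gamma(\lambda,\lambda')\,\E[L_\infty\wedge1].
\]
\end{lemma}

\begin{proof}
For a vertex set $B$, let $g(B)=\Pp(\zeta_0\cap B=\emptyset)$ and
\[
I(B)=\sum_{x\in B,\,z\notin B}w_{xz}\,\Pp(\zeta_0\cap B=\emptyset,\ z\in\zeta_0)
=\sum_{x\in B,\,z\notin B}w_{xz}\big(g(B)-g(B\cup\{z\})\big),
\]
with $w_{xz}=0$ for non-adjacent vertices. By stationarity, $\zeta$ enters the event $\{\zeta\cap B=\emptyset\}$ at the same average rate as it leaves it. For $x\in B$ we have $\Pp(\zeta_0\cap B=\{x\})=g(B\setminus\{x\})-g(B)$. Using $w_{zx}=w_{xz}$, the balance of rates reads
\[
\sum_{x\in B}\mu_x\big(g(B\setminus\{x\})-g(B)\big)=h(B)g(B)+\lambda I(B).
\]
Applied to $g$, the generator $\mathcal L$ of $\eta$ gives the left-hand side minus $\lambda' I(B)$. Hence
\begin{equation}\label{eq:generator}
\mathcal Lg(B)=h(B)g(B)-(\lambda'-\lambda)I(B).
\end{equation}

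Let $\tau$ be the first time at which $\eta_t=\emptyset$ or $L_t=1$. It has finite mean, and $L_\tau=L_\infty\wedge1$. Set $\ell=\E L_\tau$. Then
\begin{equation}\label{eq:ell}
\Pp(\eta_\tau\ne\emptyset)\le\ell,\qquad \E\int_0^\tau h(\eta_t)g(\eta_t)\,dt\le\ell .
\end{equation}
Since $g(\emptyset)=1$, the first bound gives $\E g(\eta_\tau)\ge1-\ell$. Dynkin's formula, \eqref{eq:generator} and \eqref{eq:ell} now yield
\begin{equation}\label{eq:dynkin}
1-g(\eta_0)+(\lambda'-\lambda)\,\E\int_0^\tau I(\eta_t)\,dt\le2\ell .
\end{equation}

Next we bound the probability of a collision. At time $0$ the processes intersect with probability $1-g(\eta_0)$. From a state in which they are disjoint, they jump to an intersecting state at rate
\[
h(\eta_t)+(\lambda+\lambda')\sum_{x\in\eta_t,\,z\in\zeta_t}w_{xz}.
\]
The pair $(\eta,\tau)$ is independent of $\zeta$, and $\zeta_t$ has the law of $\zeta_0$. So the expected number of such jumps in $(0,\tau]$ is
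\[
\E\int_0^\tau\big(h(\eta_t)g(\eta_t)+(\lambda+\lambda')I(\eta_t)\big)\,dt .
\]
A collision after time $\tau$ requires $\eta_\tau\ne\emptyset$. Adding the three contributions and using \eqref{eq:ell} and \eqref{eq:dynkin}, we find that the collision probability is at most
\[
2\ell+1-g(\eta_0)+(\lambda+\lambda')\,\E\int_0^\tau I(\eta_t)\,dt
\le2\ell+\frac{\lambda'+\lambda}{\lambda'-\lambda}\,2\ell
\le\Gamma(\lambda,\lambda')\,\ell.\qedhere
\]
\end{proof}

\begin{corollary}[Decorrelation of seeds]\label{cor:cov}
Let $\lambda<\lambda'$, and build $\xi^x$ and $\xi^y$ from one graphical representation of rate $\lambda$. For every $t\ge0$,
\[
\Cov\big(\one\{\xi^x_t\ne\emptyset\},\one\{\xi^y_t\ne\emptyset\}\big)
\le\Gamma(\lambda,\lambda')\min\{p^{\lambda'}(x,y),\,p^{\lambda'}(y,x)\}.
\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:coupling}, the pair $(\xi^x,\xi^y)$ can be coupled with an independent pair so that they agree unless a collision occurs. The covariance is therefore at most the probability $q$ that the independent pair collides.

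Let $\zeta$ have a single source of rate $M$ at $y$. Balancing the rates at $y$ gives $\Pp(y\notin\zeta_0)\le\mu_y/(M+\mu_y)$. If $y\in\zeta_0$, then $\zeta_t$ contains all descendants of $(y,0)$ at time $t$. Also, the rate-$\lambda'$ process from $x$ dominates $\xi^x$, and it has $L_\infty=0$ unless it infects $y$. Lemma~\ref{lem:collision} thus gives
\[
q\le\Gamma(\lambda,\lambda')\,p^{\lambda'}(x,y)+\frac{\mu_y}{M+\mu_y}.
\]
Let $M\to\infty$, and then exchange $x$ and $y$.
\end{proof}

\subsection{Returns along a peeling order}

We now show that long survival produces collisions, simply because a finite network has no room for many disjoint infections. The count can be arranged so that each infection collides with the descendants of \emph{later} sources, in any prescribed order.

\begin{lemma}[Ordered returns]\label{lem:order}
Let $v_1,\dots,v_m$ be distinct vertices of a network on $n$ vertices. Let $\lambda<\lambda'$ and $a,T>0$. For the rate-$\lambda'$ process $\eta$ started from $v_j$, put
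\[
O_j=\int_0^\infty\big|\eta_t\cap\{v_j,\dots,v_m\}\big|\,dt .
\]
Then
\[
\sum_{j=1}^m\Big(\theta^\lambda_T(v_j)-\Gamma(\lambda,\lambda')\,\E[aO_j\wedge1]\Big)_+\le\frac{n}{aT}.
\]
\end{lemma}

\begin{proof}
Use a graphical representation of rate $\lambda$, with sources of rate $a$ at $v_1,\dots,v_m$. Let $\zeta^j$ be the source process generated by the sources at $v_j,\dots,v_m$ alone.

Call a source point $(v_j,-u)$ with $u\in[0,T]$ \emph{isolated} if it has descendants at time $0$, and none of them descends from another source point located at one of $v_j,\dots,v_m$. Consider two isolated points, located at $v_j$ and $v_{j'}$ with $j\le j'$. By the definition applied to the first, their sets of descendants at time $0$ are disjoint. These sets are non-empty, so there are at most $n$ isolated points.

The Mecke equation \cite[Chapter~4]{LP} states that
\[
\E\sum_{\omega\in\mathcal P}f(\omega,\mathcal P\setminus\{\omega\})=\int\E f(\omega,\mathcal P)\,\nu(d\omega)
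\]
for a Poisson process $\mathcal P$ of intensity $\nu$ and measurable $f\ge0$. We apply it to the source points and shift time by $u$. This gives
\[
n\ge a\sum_{j=1}^m\int_0^T\Pp\big(\xi^{v_j}_u\ne\emptyset,\ \xi^{v_j}_u\cap\zeta^j_u=\emptyset\big)\,du
\ge aT\sum_{j=1}^m\Big(\theta^\lambda_T(v_j)-\Pp(\xi^{v_j}\text{ and }\zeta^j\text{ collide})\Big)_+ .
\]
By Lemma~\ref{lem:coupling}, the last probability does not change if the two processes are made independent. It can then only increase if we replace $\xi^{v_j}$ by the rate-$\lambda'$ process $\eta$. By Lemma~\ref{lem:collision}, it is at most $\Gamma(\lambda,\lambda')\,\E[aO_j\wedge1]$.
\end{proof}

\subsection{The two-step sprinkling argument}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\lambda'=(\lambda+\lambda'')/2$ and $\Gamma=\Gamma(\lambda',\lambda'')$, so that $\Gamma\ge\Gamma(\lambda,\lambda')$. Set
\[
\beta=\frac{\alpha}{8\Gamma},\qquad k=\Big\lceil\frac5\beta\Big\rceil,\qquad\delta=\frac{\beta^2}{4\Gamma}.
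\]
Given $\rho$ and $\kappa$, choose an integer $K$ with $(1-\kappa)^K\le\beta$, and set
\[
a=\frac\beta K,\qquad T_0=\frac{4k}{\alpha a\rho}.
\]

Suppose that $T\ge T_0$ and that $A_1,\dots,A_m$ are disjoint splitting patches with $m\ge\rho n$. Write $z_{j,1},\dots,z_{j,k}$ for the seeds of $A_j$. The function $t\mapsto\Pp_{\lambda'}(\xi^{A_j}_t\ne\emptyset)$ is continuous and decreases from $1$ to $0$, since the network is finite. So there is a time $t_j$ with
\begin{equation}\label{eq:median}
\Pp_{\lambda'}(\xi^{A_j}_{t_j}\ne\emptyset)=\tfrac12 .
\end{equation}
Number the patches so that $t_1\le\dots\le t_m$.

\medskip\noindent\emph{First sprinkling: from $\lambda$ to $\lambda'$.}
For each $i\le k$, apply Lemma~\ref{lem:order} to the vertices $z_{1,i},\dots,z_{m,i}$, and denote the resulting occupation times by $O_{j,i}$. If $\E[aO_{j,i}\wedge1]<4\beta$, then by (a) the $j$th term in that lemma exceeds $\alpha-4\beta\Gamma=\alpha/2$. For each $i$, this happens for at most $2n/(\alpha aT)\le\rho n/(2k)$ indices $j$. We can therefore fix one index $j$ such that $\E[aO_{j,i}\wedge1]\ge4\beta$ for \emph{all} $i\le k$. Since $aK=\beta$, it follows that
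\begin{equation}\label{eq:occupation}
\Pp(O_{j,i}\ge K)\ge3\beta\qquad\text{for all }i\le k .
\end{equation}

Fix $i$ and run the rate-$\lambda'$ process $\eta$ from $z_{j,i}$. Whenever a seed $z_{j',i}$ with $j'\ge j$ is infected and no attempt is running in $A_{j'}$, start an attempt of duration $1$ in $A_{j'}$. The attempt succeeds if, at its end, every vertex of $A_{j'}$ descends from that seed through paths inside $A_{j'}$. By (c) and monotonicity, the success probability is at least $\kappa$.

The attempts in $A_{j'}$ cover the times at which $z_{j',i}$ is infected, so at least $O_{j,i}$ attempts are made in total. By \eqref{eq:occupation} and Lemma~\ref{lem:attempts}, some attempt succeeds with probability at least $3\beta-(1-\kappa)^K\ge2\beta$. In that case $\eta$ at some time contains a whole patch $A_{j'}$ with $j'\ge j$. Apply the strong Markov property at the first such time. By \eqref{eq:median}, with conditional probability at least $1/2$ the process lives for a further $t_{j'}\ge t_j$ units of time. We conclude that
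\begin{equation}\label{eq:seed}
\theta^{\lambda'}_{t_j}(z_{j,i})\ge\beta\qquad\text{for all }i\le k .
\end{equation}

\medskip\noindent\emph{Second sprinkling: from $\lambda'$ to $\lambda''$.}
In one graphical representation of rate $\lambda'$, let $Z$ be the number of seeds $z$ of $A_j$ with $\xi^z_{t_j}\ne\emptyset$. By \eqref{eq:seed}, $\E Z\ge k\beta$. Corollary~\ref{cor:cov}, applied with the rates $\lambda'<\lambda''$, and property (b) give $\Var Z\le\E Z+k^2\Gamma\delta$. Chebyshev's inequality now shows that
\[
\Pp_{\lambda'}(\xi^{A_j}_{t_j}=\emptyset)\le\Pp(Z=0)\le\frac1{k\beta}+\frac{\Gamma\delta}{\beta^2}\le\frac15+\frac14<\frac12 .
\]
This contradicts \eqref{eq:median}.
\end{proof}

\section{Absence of weak survival}

It remains to construct splitting patches when returns are rare. At a given rate, call two distinct vertices $x,y$ \emph{$\delta$-partners} if $p(x,y)>\delta$ and $p(y,x)>\delta$. Property (b) says that no two seeds of a patch are $\delta$-partners at rate $\lambda''$.

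\begin{lemma}[Many partners force a late return]\label{lem:partners}
For all $\delta\in(0,1)$ and $s,M>0$ there exists $m=m(\delta,s,M)$ with the following property. In any network, finite or not, and at any rate, if a vertex $z$ has $m$ distinct $\delta$-partners with recovery rates at most $M$, then $r_s(z)\ge\delta^2/4$.
\end{lemma}

\begin{proof}
Choose $m$ with $(1-e^{-sM})^{\delta m/2}\le\delta/4$. Start the process from $z$. The number of the $m$ partners that are ever infected has mean at least $\delta m$. It is therefore at least $\delta m/2$ with probability at least $\delta/2$.

When a partner is first infected, start an attempt that succeeds if this vertex has no recovery mark during the next $s$ units of time. By Lemma~\ref{lem:attempts}, some attempt succeeds with probability at least $\delta/4$. Then one of the partners is infected at a time $\ge s$. There is a first such time, because arrows into these finitely many vertices do not accumulate. By the strong Markov property at that time, $z$ is subsequently infected with conditional probability at least $\delta$.
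\end{proof}

\subsection{Finite graphs and quasi-transitive graphs}

For graphs of bounded degree, the patches are segments of a spanning tree. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:segments}
A finite connected graph with maximum degree at most $\Delta$ and at least $N$ vertices can be partitioned into connected sets, each of size between $N$ and $(\Delta+1)N$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take $k$ and $\delta$ from Proposition~\ref{prop:main}, with $\alpha/2$ in place of $\alpha$, and put $c=\alpha\delta^2/16$. Given $s>0$ and $\Delta$, let $m=m(\delta,s,1)$ be as in Lemma~\ref{lem:partners}, and set
\[
N=\Big\lceil\frac{8km}\alpha\Big\rceil,\qquad\rho=\frac{\alpha}{8(\Delta+1)N}.
\]
There are finitely many connected graphs with at most $(\Delta+1)N$ vertices. So we can choose $\kappa>0$ such that property (c) holds for each of them, from every starting vertex. Finally, choose $T\ge T_0(\rho,\kappa)$ so large that $\theta^\lambda_T<\alpha/2$ on every graph with fewer than $N$ vertices.

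Suppose that $\sum_x\theta^\lambda_T(x)\ge\alpha n$ and $\sum_x r^{\lambda''}_s(x)<cn$. Call $x$ \emph{useful} if $\theta^\lambda_T(x)\ge\alpha/2$ and $r^{\lambda''}_s(x)<\delta^2/4$. At least $\alpha n/2$ vertices satisfy the first condition, and fewer than $\alpha n/4$ violate the second. So there are at least $\alpha n/4$ useful vertices. All of them lie in components of size at least $N$.

Cut these components into pieces by Lemma~\ref{lem:segments}. The pieces with fewer than $km$ useful vertices together contain at most $kmn/N\le\alpha n/8$ of them. Hence at least $\rho n$ pieces contain $km$ or more useful vertices. By Lemma~\ref{lem:partners}, a useful vertex has fewer than $m$ $\delta$-partners at rate $\lambda''$. In each of these pieces we can therefore greedily choose $k$ useful vertices, no two of which are $\delta$-partners. This produces at least $\rho n$ disjoint splitting patches, contrary to Proposition~\ref{prop:main}.
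\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
Let $\lambda_1(G)<\lambda<\lambda''$. There are finitely many orbits, so for some $\alpha>0$ the survival probability at rate $\lambda$ is at least $3\alpha$ from every vertex. Take $c$ from Theorem~\ref{thm:finite}. Fix $s$, and let $T$ be the corresponding time.

Choose $R$ such that, for every $x$, the rate-$\lambda$ process from $x$ confined to $B_R(x)$ is alive at time $T$ with probability at least $2\alpha$. Since $G$ is amenable and has bounded degree, there is a finite set $F$ such that $B_R(x)\subseteq F$ for at least half of the vertices $x\in F$. The graph induced by $F$ then satisfies the hypothesis of Theorem~\ref{thm:finite}. So some $x\in F$ has $r^{\lambda''}_s(x)\ge c$ in that graph, and hence also in $G$.

Now $r_s^{\lambda''}$ decreases in $s$ and is constant on each of the finitely many orbits. Thus some vertex $x$ satisfies $r^{\lambda''}_s(x)\ge c$ for all $s$, and the process survives locally at rate $\lambda''$ with positive probability. As $\lambda''>\lambda_1(G)$ was arbitrary, $\lambda_2(G)=\lambda_1(G)$.

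For the last assertion, fix a rate above $\lambda_1(G)$. Let $\mathcal A$ be the event that every vertex is infected at arbitrarily large times. If one vertex is infected at arbitrarily large times, then almost surely so are its neighbors, by Lemma~\ref{lem:attempts}. Hence $\mathcal A$ has probability at least some $c'>0$ from every non-empty initial set. Given the past up to time $t$, its conditional probability is therefore at least $c'$ whenever $\xi_t\ne\emptyset$. By L\'evy's zero--one law, $\mathcal A$ occurs almost surely on survival.
\end{proof}

\subsection{Random networks}

When degrees and rates are unbounded, we use balls as patches. The time $T_0$ in Proposition~\ref{prop:main} does not depend on the degrees or rates outside the patches, so no moment assumption is needed.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Suppose the theorem fails. Then there are rationals $\lambda<\lambda''$ such that the event
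\[
\mathcal E=\{\lambda_1(G)<\lambda<\lambda''<\lambda_2(G)\}
\]
has positive probability. On $\mathcal E$ the network is infinite, and the survival probability at rate $\lambda$ is positive from every vertex. Call $x$ \emph{strong} if this probability is at least $2\alpha$ and $\mu_x\le1/\alpha$. Fix $\alpha>0$ so small that, with positive probability, $\mathcal E$ holds and $o$ is strong. Take $k$ and $\delta$ from Proposition~\ref{prop:main}.

Almost surely on this event there are infinitely many strong vertices. Indeed, whenever $G$ is infinite and has finitely many strong vertices, let every vertex send unit mass to each of them, divided by their number. The root sends at most unit mass, while a strong root receives infinite mass. By the mass transport principle, the latter has probability zero.

On $\mathcal E$ we also have $r^{\lambda''}_s(z)\to0$ as $s\to\infty$, for every vertex $z$. By Lemma~\ref{lem:partners}, each vertex then has only finitely many strong $\delta$-partners at rate $\lambda''$. So we can greedily choose $k$ strong vertices, no two of which are $\delta$-partners.

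Given $R_0$, $N$ and $\kappa$, call a vertex $y$ a \emph{center} if $|B_{2R_0}(y)|\le N$ and $B_{R_0}(y)$ contains $k$ strong vertices that satisfy (b) in $G$ and (c) with $A=B_{R_0}(y)$. Every ball is finite and connected, so the probabilities in (c) are positive. We can therefore fix $R_0$, then $N$ and $\kappa$, and then $\rho_0>0$, so that
\[
\Pp(o\text{ is a center})\ge3\rho_0 .
\]
Put $\rho=\rho_0/N$, and let $T=T_0(\rho,\kappa)$.

Call a center $y$ an \emph{$R$-center} if its $k$ vertices can be chosen so that, in addition, the rate-$\lambda$ process from each of them, confined to $B_R(y)$, is alive at time $T$ with probability at least $\alpha$. Every center is an $R$-center for all large $R$. So we can fix $R\ge R_0$ with $\Pp(o\text{ is an $R$-center})\ge2\rho_0$.

Take a partition $\Pi$ from Definition~\ref{def:amenable}, with this $R$ and $\eps=\rho_0$. Let $\mathcal C$ be the set of $R$-centers $y$ with $B_R(y)\subseteq\Pi(y)$. Let every vertex of $\mathcal C$ spread unit mass evenly over its part. The mass transport principle gives
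\[
\E\,\frac{|\mathcal C\cap\Pi(o)|}{|\Pi(o)|}=\Pp(o\in\mathcal C)\ge\rho_0 .
\]
Hence, in some realization, a part $F$ of $\Pi$ contains at least $\rho_0|F|$ vertices of $\mathcal C$. Select these vertices greedily, each time discarding the at most $N$ vertices within distance $2R_0$ of the selected one. We obtain at least $\rho|F|$ disjoint balls $B_{R_0}(y)$ with $y\in\mathcal C\cap F$.

Each of these balls is a splitting patch of the finite network induced by $F$. Properties (a) and (c) hold because $B_R(y)\subseteq F$. Property (b) holds because passing to a subnetwork can only decrease $p^{\lambda''}$. This contradicts Proposition~\ref{prop:main}.
\end{proof}

\appendix

\section{Proofs of the auxiliary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
The first process starts from a deterministic set, so the initial laws agree. Suppose the pair is in a state $(B,B')$ with $B\cap B'=\emptyset$. The first coordinate is moved only by the marks on $B$ and the arrows leaving $B$. The second is moved only by the marks on $B'$, the arrows leaving $B'$, and the source points, if there are any. These are disjoint families of independent Poisson processes. So the jump rates out of every such state are those of the independent pair, and the two chains stopped at the first collision have the same law.
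\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:attempts}]
Work on the event $\sigma_K<\infty$, and condition on the past up to time $\sigma_K$. This determines the set $D$ in which the $K$th attempt takes place, and the outcomes of all earlier attempts in $D$. The outcomes of the other earlier attempts depend only on this past and on later marks and arrows in sets disjoint from $D$. By the strong Markov property of Poisson processes, these are independent of the later marks and arrows inside $D$. So the $K$th attempt fails with conditional probability at most $1-\kappa$, given the failure of the earlier ones. The bound follows by induction on $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:segments}]
Take a rooted spanning tree. While at least $N$ vertices remain, choose a deepest vertex whose remaining subtree has at least $N$ vertices, and remove this subtree as a piece. Its size is at most $1+\Delta(N-1)\le\Delta N$. At the end fewer than $N$ vertices remain. If there are any, they form a connected set adjacent to the last piece, and we add them to that piece.
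\end{proof}

\end{document}
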